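\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Symplectic forms beyond the K\"ahler cone]{Symplectic forms beyond the K\"ahler cone and exact fillings of lens spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

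\begin{abstract}
We show that a sufficiently negative divisor in a symplectic six-manifold is no obstacle to deforming the symplectic form: by a deformation supported near the divisor, the restriction of the symplectic class to it can be pushed through zero. For a plane $\CP^2$ with normal bundle $\cO(-d)$, $d\geq1$, this is possible if and only if $d\geq4$. It is also possible for every integral symplectic four-manifold, once the normal bundle is a suitable high power. On a K\"ahler threefold, the deformation leaves the K\"ahler cone through a divisorial face, and the hard Lefschetz property fails on that face. As a consequence, the standard contact lens space $S^5/\Z_d$ has an exact symplectic filling for every $d\geq4$, although it is the link of a rigid singularity and has no Stein filling. The construction uses holomorphic foliations without invariant closed currents.
\end{abstract}
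\maketitle

\section{Introduction}

A closed symplectic manifold $(X,\omega)$ of dimension $2n$ has the \emph{hard Lefschetz property} if multiplication by $[\omega]^{n-k}$ maps $H^k(X;\R)$ isomorphically onto $H^{2n-k}(X;\R)$ for all $k\leq n$. K\"ahler forms have this property. Cho \cite{Cho} discovered that it can be lost along a path of symplectic forms which starts at a K\"ahler form. His manifold is a sphere bundle over a $K3$ surface, and the path is built from the holomorphic two-form of the base. Any such path has to leave the K\"ahler cone. So behind this example lies a general problem about the boundary of that cone.

\begin{question}\label{q:main}
Let $(X,\omega,J)$ be a compact K\"ahler manifold, and let $\alpha$ be a class of positive volume on the boundary of the K\"ahler cone. When can $\omega$ be deformed, through symplectic forms, to the class $\alpha$ and beyond it?
\end{question}

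In dimension four the two cones were compared by Dr\u{a}ghici \cite{Dr}, and Li and Usher found a local answer for faces defined by a smooth curve.

\begin{theorem}\cite{LU}\label{t:LU}
Let $C$ be a connected embedded symplectic surface of negative square in a closed symplectic four-manifold. Unless $C$ is a sphere of square $-1$, the symplectic form can be deformed in the direction of $\PD[C]$ until the area of $C$ is negative.
\end{theorem}

In dimension six, Lindsay and Panov \cite{LiP} showed that Tolman's manifold carries symplectic forms that are compatible with no K\"ahler structure. Our concern is with the faces on which a whole divisor $D$ collapses, so that $\alpha|_D=0$. Then $\alpha\cup\PD[D]=0$, and a symplectic form in the class $\alpha$ necessarily violates the hard Lefschetz property.

\begin{definition}\label{d:negative}
Let $D$ be a closed connected four-dimensional symplectic submanifold of a closed symplectic six-manifold $(X,\omega)$, and write its normal bundle as $L^{-1}$. We call $D$ a \emph{negative divisor} if $\omega|_D=a\Theta$, where $a>0$ and $[\Theta]=c_1(L)$ in $H^2(D;\R)$.

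We call a negative divisor \emph{reversible} if, for every neighborhood $U$ of $D$, there are $\epsilon>0$ and a smooth path of symplectic forms $\omega_s$, $0\leq s\leq a+\epsilon$, such that
\[
\omega_0=\omega,\qquad \omega_s=\omega\ \text{ outside } U,\qquad [\omega_s]=[\omega]+s\,\PD[D].
\]
\end{definition}

Along such a path $[\omega_s]|_D=(a-s)c_1(L)$, which changes sign at $s=a$. Our main result is a six-dimensional counterpart of Theorem \ref{t:LU}. The Fubini--Study form $\omega_{FS}$ is normalized to have area one on a line.

\begin{theorem}\label{t:main}
Let $D$ be a negative divisor in a closed symplectic six-manifold $(X,\omega)$, with $\Theta$ and $L$ as above.
\begin{enumerate}
\item Suppose that $(D,\Theta,L)=(\CP^2,d\cdot\omega_{FS},\cO(d))$ with $d\geq1$. Then $D$ is reversible if and only if $d\geq4$. For $d\leq3$, every symplectic form joined to $\omega$ by a path of symplectic forms is positive on the lines of $D$.
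\item Suppose that $\Theta$ is a K\"ahler form and $L\cong A^{d}$, where $A$ is ample and globally generated and $d\geq4$. Then $D$ is reversible.
\item For every closed connected symplectic four-manifold $(D,\sigma)$ and every line bundle $A$ with $c_1(A)=[\sigma]$, there is an integer $k_0$ such that $D$ is reversible whenever $(\Theta,L)=(4k\sigma,A^{4k})$ with $k\geq k_0$.
\end{enumerate}
\end{theorem}

We give two applications. The first concerns Question \ref{q:main}. Since Theorem \ref{t:main} is local, it asks nothing of the rest of $X$, and no global holomorphic two-form is needed.

\begin{corollary}\label{c:Kahler}
Let $(X,\omega,J)$ be a compact K\"ahler threefold containing a plane with normal bundle $\cO(-d)$, $d\geq4$, and let $\omega_s$ be a path as in Definition \ref{d:negative}.
\begin{enumerate}
\item The map $[\omega_s]\cup:H^2(X;\R)\to H^4(X;\R)$ is an isomorphism for $s\neq a$, and has a one-dimensional kernel for $s=a$.
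\item For $s>a$, the class $[\omega_s]$ has a neighborhood in the symplectic cone which contains no K\"ahler class of any complex structure on $X$.
\end{enumerate}
\end{corollary}

In dimension six the image of the map in (1) is the space of symplectically harmonic classes of degree four \cite{Yan}. So each of these threefolds exhibits the jump in harmonic cohomology that Khesin and McDuff asked for (see \cite{Yan,Cho}).

The second application is to contact topology. An \emph{exact filling} of a contact manifold $(Y,\xi)$ is a compact manifold $W$ with boundary $Y$ and a one-form $\lambda$ such that $d\lambda$ is symplectic, the Liouville vector field points outward, and $\xi=\ker\lambda|_Y$. Isolated quotient singularities of complex dimension at least three are rigid \cite{Sch}, so their links cannot be filled by Milnor fibers. These links have no Stein fillings either, for topological reasons (cf.\ \cite{EKP}). Eliashberg conjectured that the standard $\R P^{2n-1}$ has no exact filling for $n\geq3$. Zhou \cite{Zh1,Zh2} proved this (see also \cite{GN}), and proved the same for many other links, including those of all terminal quotient singularities of dimension three. One might expect that no link of an isolated quotient singularity of dimension at least three is exactly fillable. This is false.

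\begin{theorem}\label{t:filling}
Let $d\geq4$, and let $\Z_d$ act on $S^5\subset\C^3$ by scalars. Then the disc bundle of $\cO(-d)\to\CP^2$ is an exact filling of the standard contact structure on $S^5/\Z_d$.

More generally, for $(D,\Theta,L)$ as in Theorem \ref{t:main} (2) or (3), the disc bundle of $L^{-1}$ is an exact filling of the prequantization bundle of $(D,\Theta)$ with Euler class $-c_1(L)$.
\end{theorem}

To our knowledge, these are the first exact fillings of links of isolated quotient singularities of dimension at least three. They have $H^4\neq0$, so, like the domains of McDuff \cite{McD}, they are not Weinstein. For lens spaces they are simply connected.

Here is an outline of the construction. Let $L$ be a Hermitian line bundle over a closed symplectic four-manifold $(D,\Theta)$, with a unitary connection $\nabla$ of curvature $-2\pi i\Theta$. Let $b$ be a complex one-form on $D$ with values in $L$, and let $\gamma$ be a real one-form on $D$. To each vector $v\in L^{-1}_x$ we attach the two-form
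\begin{equation}\label{e:h}
h_v=\pi|v|^2\,\Theta+\re(v\,d^\nabla b)+\tfrac i2\,b\wedge\bar b+d\gamma
\end{equation}
on $T_xD$.

\begin{definition}
The triple $(D,\Theta,L)$ is \emph{admissible} if $\nabla$, $b$ and $\gamma$ can be chosen so that $h_v+u\Theta$ is non-degenerate for all $v\in L^{-1}$ and all $u\geq0$.
\end{definition}

\begin{proposition}\label{p:construction}
Let $(D,\Theta,L)$ be admissible. Then every negative divisor of this type is reversible, and the disc bundle of $L^{-1}$ is an exact filling of its prequantization boundary.
\end{proposition}

If $b$ is holomorphic, the second term of \eqref{e:h} has type $(2,0)+(0,2)$ and does not affect positivity on complex lines. The third term is positive except along the foliation $\ker b$. It therefore remains to find an exact form that is positive along the leaves. This is a question about the dynamics of the foliation, and on $\CP^2$ it has a positive answer from $d=4$ on.

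\begin{proposition}\label{p:plane}
For $d\geq4$ the triple $(\CP^2,d\cdot\omega_{FS},\cO(d))$ is admissible. Moreover, $\nabla$, $b$ and $\gamma$ can be chosen so that every $h_v$ tames the standard complex structure $J_0$.
\end{proposition}

All other cases are obtained by pulling back from the plane.

\begin{proposition}\label{p:cover}
For each $d\geq4$ there is $\epsilon_d>0$ with the following property. Let $(D,\Theta)$ be a closed symplectic four-manifold with a compatible almost complex structure $J$, and let $f:D\to\CP^2$ be a smooth map with $[\Theta]=f^*c_1(\cO(d))$. Assume that for each $x\in D$ there are linear complex structures $J'$ on $T_xD$ and $J''$ on $T_{f(x)}\CP^2$ such that
\[
\|J'-J\|\leq\tfrac12,\qquad \|J''-J_0\|\leq\epsilon_d,\qquad df_x\circ J'=J''\circ df_x .
\]
Then $(D,\Theta,f^*\cO(d))$ is admissible.
\end{proposition}

Several ideas come from earlier work. Adding the real part of a holomorphic two-form to a semi-positive form is the mechanism of \cite{Cho}, and is closely related to the way Lee and Parker \cite{LP} use such forms to remove holomorphic curves. In our case the two-form is the exact form $d(vb)$ on the normal bundle. The duality between positive forms and closed currents is due to Sullivan \cite{Su}. Correcting a pulled-back form by a small exact term follows Auroux \cite{Au}.

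Our results are limited to real dimension six. We do not determine the largest possible $\epsilon$ in Definition \ref{d:negative}, and we do not decide whether $S^5/\Z_3$ has some exact filling.

Section 2 contains the construction and the proof of Proposition \ref{p:construction}. Section 3 collects the facts about foliations that we use. Propositions \ref{p:plane} and \ref{p:cover} are proved in Section 4. In Section 5 we deduce the main results and give examples.

\section{Construction}

Let $(D,\Theta,L,\nabla)$ be as in the introduction. Let $N$ be the total space of $L^{-1}$ with the dual connection, and identify $D$ with its zero section. Forms on $D$ are pulled back to $N$ without a change of notation.

A local unitary frame gives a fiber coordinate $v$ and a real one-form $\kappa$ on $D$ such that
\[
\nabla v=dv+i\kappa v,\qquad d^\nabla b=db-i\kappa\wedge b,\qquad d\kappa=2\pi\Theta .
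\]
Put $\rho=\pi|v|^2$ and $\theta=(d\arg v+\kappa)/2\pi$. The form $\theta$ is globally defined on $N\setminus D$ and satisfies $d\theta=\Theta$. Its restriction to a circle bundle $\{\rho=\mathrm{const}\}$ is the prequantization contact form. The form $\lambda_0=\rho\theta$ extends smoothly over $D$, and
\[
d\lambda_0=\tfrac i2\,\nabla v\wedge\overline{\nabla v}+\rho\,\Theta .
\]
This form is degenerate along $D$. The product $vb$ is a globally defined complex one-form on $N$, and we use it to remove the degeneracy.

\begin{lemma}\label{l:square}
Let $t>0$ and $u\in\R$. The closed two-form
\[
d\bigl(\lambda_0+t\re(vb)+t^2\gamma\bigr)+u\Theta
\]
is non-degenerate at $v\in N$ if and only if $h_{v/t}+ut^{-2}\Theta$ is non-degenerate.
\end{lemma}

\begin{proof}
We have $d(vb)=\nabla v\wedge b+v\,d^\nabla b$. Put $\zeta=\nabla v+it\bar b$. Expanding gives
\[
\tfrac i2\,\zeta\wedge\bar\zeta=\tfrac i2\,\nabla v\wedge\overline{\nabla v}+t\re(\nabla v\wedge b)-t^2\,\tfrac i2\,b\wedge\bar b .
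\]
Hence the form in the statement equals
\[
\tfrac i2\,\zeta\wedge\bar\zeta+(\rho+u)\Theta+t\re(v\,d^\nabla b)+t^2\bigl(\tfrac i2\,b\wedge\bar b+d\gamma\bigr)
=\tfrac i2\,\zeta\wedge\bar\zeta+t^2h_{v/t}+u\Theta .
\]
The form $\zeta$ restricts to $dv$ on the fiber. Thus $T_vN$ is the direct sum of the tangent space of the fiber and $\ker\zeta$, and $\ker\zeta$ projects isomorphically to $TD$. The first term on the right is an area form on the first summand and annihilates the second. The remaining terms annihilate the first summand. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:construction}]
Choose $\nabla$, $b$ and $\gamma$ as in the definition of admissibility. Fix $a,\delta>0$ and let $W=\{\rho\leq\delta\}\subset N$. The form
\[
\Omega_a=d\lambda_0+a\Theta=d\bigl((a+\rho)\theta\bigr)
\]
is symplectic on $W$. It restricts to $a\Theta$ on $D$, with symplectic normal bundle $L^{-1}$. If $D\subset X$ is a negative divisor with $\omega|_D=a\Theta$, then for small $\delta$ the symplectic neighborhood theorem \cite{MS1} identifies $(W,\Omega_a)$ with a neighborhood of $D$ inside the given set $U$. So it suffices to deform $\Omega_a$ on $W$, keeping it fixed near $\partial W$.

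We first shrink $D$. Choose a smooth function $g_0$ on $[0,\delta]$ with $g_0'>0$, equal to $\rho$ for $\rho\leq\delta/2$ and to $a+\rho$ for $\rho\geq3\delta/4$. For $u\in\R$ put
\[
g_u=\Bigl(1-\frac ua\Bigr)g_0+\frac ua\,(a+\rho),\qquad
\Omega_u=d(g_u\theta)=g_u'\,d\rho\wedge\theta+g_u\Theta .
\]
On $\{\rho\leq\delta/2\}$ we have $g_u=\rho+u$, so $\Omega_u$ extends over $D$ as $d\lambda_0+u\Theta$. On $\{\rho\geq3\delta/4\}$ it equals $\Omega_a$. For $0\leq u\leq a$ both $g_u$ and $g_u'$ are positive when $\rho>0$, so $\Omega_u$ is symplectic on $W\setminus D$. The closed form $\Omega_u-\Omega_a$ vanishes near $\partial W$, and its integral over a fiber is
\[
(g_u-g_a)(\delta)-(g_u-g_a)(0)=a-u .
\]
It therefore represents $a-u$ times the Thom class.

Next we perturb near $D$. Let $\chi(\rho)$ be a smooth function equal to $1$ for $\rho\leq\delta/4$ and to $0$ for $\rho\geq\delta/2$, and put
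\[
\mu_t=\chi(\rho)\bigl(t\re(vb)+t^2\gamma\bigr).
\]
On $\{\rho\leq\delta/4\}$, the form $\Omega_u+d\mu_t$ is non-degenerate for all $u\geq0$ and $t>0$, by Lemma \ref{l:square} and admissibility. On the compact set $\{\delta/4\leq\rho\leq\delta\}$, the forms $\Omega_u$ with $0\leq u\leq a$ are a compact family of non-degenerate forms. Hence there is $t_0>0$ such that $\Omega_u+d\mu_t$ is symplectic on all of $W$ whenever $0\leq u\leq a$ and $0<t\leq t_0$.

Now define
\[
\omega_s=\Omega_{a-s}+d\mu_{t_0s/a}.
\]
Then $\omega_0=\Omega_a$, and $\omega_s$ is symplectic for $0\leq s\leq a$. Since $W$ is compact, it stays symplectic for $s\leq a+\epsilon$ with some $\epsilon>0$. All these forms agree near $\partial W$, and $\omega_s-\omega_0$ represents $s$ times the Thom class. Extending them by $\omega$ shows that $D$ is reversible.

Finally, $\omega_a=d\lambda$ for $\lambda=g_0\theta+\mu_{t_0}$. This one-form is smooth on $W$, because $g_0\theta=\lambda_0$ near $D$. Near $\partial W$ it equals $(a+\rho)\theta$, whose Liouville vector field is $(a+\rho)\partial_\rho$. So $(W,\lambda)$ is an exact filling of $(\partial W,\ker\theta)$.
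\end{proof}

\section{Holomorphic foliations and closed currents}

In this section $(D,J,\Theta)$ is a compact K\"ahler surface, and $L$ is a holomorphic Hermitian line bundle whose Chern connection $\nabla$ has curvature $-2\pi i\Theta$. Let $b\in H^0(D,\Omega^1_D\otimes L)$ have finitely many zeros. Away from the zeros, $\ker b$ is tangent to a holomorphic foliation by curves.

A compact curve is \emph{invariant} if $b$ pulls back to zero on its smooth part. Near a zero, we can write $b$ in a local frame as the contraction of $dx\wedge dy$ with a holomorphic vector field. The zero is \emph{hyperbolic} if the linear part of this field has two nonzero eigenvalues whose ratio $\tau$ is not real. By Poincar\'e's linearization theorem \cite{IY}, the foliation is then generated by $x\partial_x+\tau y\partial_y$ in suitable local coordinates.

Consider the compact set
\[
\mathcal S=\{\xi\in TD:\ |\xi|=1,\ b(\xi)=0\}.
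\]
It contains all unit vectors over the zeros of $b$. A finite positive measure $\nu$ on $\mathcal S$ defines a positive current of bidimension $(1,1)$,
\[
T_\nu(\beta)=\int_{\mathcal S}\beta(\xi,J\xi)\,d\nu(\xi),
\]
and we call such a current \emph{directed}. The following lemma is an instance of Sullivan's duality \cite{Su}.

\begin{lemma}\label{l:duality}
If there is no nonzero closed directed current, then there is a real one-form $\gamma$ such that $\frac i2 b\wedge\bar b+d\gamma$ tames $J$.
\end{lemma}

\begin{proof}
The functions $\xi\mapsto d\gamma(\xi,J\xi)$ form a linear subspace of $C(\mathcal S)$. Suppose that it misses the open convex cone of strictly positive functions. Then the Hahn--Banach theorem gives a nonzero positive measure $\nu$ that annihilates the subspace. This says that $T_\nu$ is closed, contrary to the hypothesis.

So some $d\gamma_0(\xi,J\xi)$ is positive on $\mathcal S$, and hence on an open neighborhood of $\mathcal S$ in the unit tangent bundle. The function
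\[
\tfrac i2\,(b\wedge\bar b)(\xi,J\xi)=|b(\xi)|^2
\]
is non-negative, and it is bounded away from zero outside that neighborhood. Therefore a small positive multiple of $\gamma_0$ has the required property.
\end{proof}

The next lemma is known in the theory of foliations (see \cite{Br,FS}). We include a proof, whose last step uses Bott's connection \cite{Bo}.

\begin{lemma}\label{l:nocurrent}
If all zeros of $b$ are hyperbolic and there is no invariant compact curve, then every closed directed current is zero.
\end{lemma}

\begin{proof}
Let $T=T_\nu$ be closed. Take a flow box with coordinates $(x,y)$ in which the leaves are $\{y=\mathrm{const}\}$. There $T$ evaluates the $\frac i2dx\wedge d\bar x$ component of a form against a positive measure. Closedness says that this measure is invariant under translations in $x$. So $T$ is an integral of plaques against a transverse measure $m$, and these transverse measures are invariant under holonomy.

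\emph{Step 1: $m$ has no atoms.} An atom would give a plaque along which the Lelong numbers of $T$ are at least some $c>0$. By Siu's theorem \cite{Siu}, the points of $D$ with Lelong number at least $c$ form a proper analytic subset. This subset would contain an irreducible compact curve through an open part of the plaque. That curve would be invariant, which is excluded.

\emph{Step 2: $T$ vanishes near the zeros of $b$.} Choose linearizing coordinates on a neighborhood of the closed unit bidisc, so that the leaves are parametrized by $z\mapsto(xe^{z},ye^{\tau z})$. Let $\Delta=\{1\}\times\{|y|<1\}$. Since $\tau\notin\R$, the holonomy around the circle $|x|=1$, in one of the two directions, is $y\mapsto\eta y$ with $|\eta|<1$. Thus $m(\Delta)=m(\eta^j\Delta)$ for all $j\geq0$. As $m(\Delta)$ is finite, we get $m(\Delta)=m(\{0\})=0$.

Every point of the open bidisc with $x\neq0$ is joined to $\Delta$ by a path in its leaf. Indeed, moving $z$ along the line $i\bar\tau\R$ keeps $|y|$ fixed and changes $|x|$, so we can reach $|x|=1$. Then we move $z$ along $i\R$, in the direction in which $|y|$ decreases, until $x=1$. Hence the support of $T$ meets the open bidisc only in $\{x=0\}$. By Step 1, it meets the bidisc at most in the origin. A closed positive current of bidimension $(1,1)$ has no mass at a point, so $T$ vanishes on the bidisc.

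\emph{Step 3: $T=0$.} The form $d^\nabla b$ has type $(2,0)$. As $D$ is a surface, we can write $d^\nabla b=\phi\wedge b$ away from the zeros of $b$, with a smooth $(1,0)$-form $\phi$. Applying $d^\nabla$ gives
\[
-2\pi i\,\Theta\wedge b=d\phi\wedge b .
\]
It follows that $\Theta$ and $-\frac1{2\pi}d(\im\phi)$ agree on $\ker b$. By Step 2 there is a smooth function $\psi$ which vanishes near the zeros of $b$ and equals $1$ near the support of $T$. Then
\[
\nu(\mathcal S)=T(\Theta)=-\tfrac1{2\pi}\,T\bigl(d(\psi\im\phi)\bigr)=0 . \qedhere
\]
\end{proof}

Foliations of the plane without invariant curves were found by Jouanolou. For an integer $e\geq1$, consider the vector fields
\[
R=z_0\partial_0+z_1\partial_1+z_2\partial_2,\qquad V=z_1^e\partial_0+z_2^e\partial_1+z_0^e\partial_2
\]
on $\C^3$. The one-form $b_e=\iota_R\iota_V(dz_0\wedge dz_1\wedge dz_2)$ is annihilated by $R$ and has homogeneous coefficients of degree $e+1$. It is therefore a section of $\Omega^1_{\CP^2}\otimes\cO(e+2)$.

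\begin{theorem}\cite{Jo}\label{t:Jouanolou}
For $e\geq2$, the foliation of $\CP^2$ defined by $b_e$ has no invariant algebraic curve.
\end{theorem}

\section{Proof of Proposition \ref{p:plane} and Proposition \ref{p:cover}}

Throughout this section $d\geq4$ and $\Theta_0=d\cdot\omega_{FS}$. We give $\cO(d)$ its standard metric and its Chern connection $\nabla$.

\begin{proof}[Proof of Proposition \ref{p:plane}]
Take $b=b_e$ with $e=d-2\geq2$. We check that its zeros are hyperbolic. At a zero we have $V=cR$ for some $c\in\C$, that is, $z_{j+1}^e=cz_j$ for $j\in\Z/3$. If one coordinate vanished, all would vanish. So all three coordinates and $c$ are nonzero.

In the coordinates $w_j=\log z_j$, the components of $V$ are $\exp(ew_{j+1}-w_j)$. Their derivative at the zero is $c(eP-I)$, where $P$ is a cyclic permutation matrix. Up to a scalar, the linear part of the induced field on $\CP^2$ is the map that $eP-I$ induces on $\C^3/\C(1,1,1)$. Its eigenvalues are
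\[
-1-\frac e2\pm i\,\frac{\sqrt3\,e}2 .
\]
They are conjugate, and are neither real nor purely imaginary. Hence their ratio is not real. In particular, the zeros are isolated and hyperbolic.

By Theorem \ref{t:Jouanolou} and Lemmas \ref{l:nocurrent} and \ref{l:duality}, there is $\gamma$ such that $h_0=\frac i2b\wedge\bar b+d\gamma$ tames $J_0$. Since $d^\nabla b$ has type $(2,0)$, it vanishes on every pair $(\xi,J_0\xi)$. Therefore
\begin{equation}\label{e:tame}
h_v(\xi,J_0\xi)=\pi|v|^2\,\Theta_0(\xi,J_0\xi)+h_0(\xi,J_0\xi)>0
\end{equation}
for all $v$ and all $\xi\neq0$. So $h_v+u\Theta_0$ tames $J_0$ for every $u\geq0$, and is non-degenerate.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:cover}]
Let $b$, $\gamma$ and $h_v$ be the data on $\CP^2$ just constructed. By \eqref{e:tame}, the forms $h_v/(1+|v|^2)$ tame $J_0$ uniformly in $v$, and by \eqref{e:h} they are uniformly bounded. Hence there are constants $c>0$ and $0<\epsilon_d\leq\frac12$ such that
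\begin{equation}\label{e:uniform}
h_v(\eta,J''\eta)\geq c\,(1+|v|^2)\,|\eta|^2,\qquad \Theta_0(\eta,J''\eta)\geq0
\end{equation}
for all $v$, all tangent vectors $\eta$, and all $J''$ with $\|J''-J_0\|\leq\epsilon_d$.

Let $f$ be as in the statement, and choose a real one-form $\beta$ on $D$ with $d\beta=\Theta-f^*\Theta_0$. For $0<\delta\leq1$ put
\[
\nabla'=f^*\nabla-2\pi i\delta\beta,\qquad b'=f^*b,\qquad \gamma'=f^*\gamma+\delta\beta .
\]
The connection $\nabla'$ on $f^*\cO(d)$ has curvature $-2\pi i\Theta_\delta$, where
\[
\Theta_\delta=(1-\delta)f^*\Theta_0+\delta\Theta .
\]
The forms \eqref{e:h} attached to $(\Theta_\delta,\nabla',b',\gamma')$ are
\[
h'_v=f^*h_v+\delta r_v,\qquad r_v=(1+\pi|v|^2)\,d\beta+\re(-2\pi i\,v\,\beta\wedge f^*b).
\]

Fix $x\in D$ and the corresponding $J'$ and $J''$. Let $\xi\in T_xD$ be a unit vector for the metric $\Theta(\cdot,J\cdot)$, and put $y=|df(\xi)|$. Then $\Theta(\xi,J'\xi)\geq\frac12$ and $df(J'\xi)=J''df(\xi)$. By \eqref{e:uniform},
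\[
\Theta_\delta(\xi,J'\xi)\geq\tfrac\delta2,\qquad (f^*h_v)(\xi,J'\xi)\geq c\,(1+|v|^2)\,y^2 .
\]
The quantities $f^*\Theta_0(\xi,J'\xi)$, $f^*b(\xi)$ and $f^*b(J'\xi)$ are all bounded by a constant times $y$. It follows that
\[
r_v(\xi,J'\xi)\geq(1+|v|^2)\bigl(\tfrac12-Cy\bigr)
\]
for a constant $C>0$ independent of $x$, $\xi$, $v$ and $\delta$. Altogether,
\[
h'_v(\xi,J'\xi)\geq(1+|v|^2)\bigl(cy^2-\delta Cy+\tfrac\delta2\bigr).
\]
For $\delta<2c/C^2$ the right side is positive for every $y$. Fix such a $\delta$. Then $h'_v+u\Theta_\delta$ tames $J'$ for all $v$ over $x$ and all $u\geq0$. Non-degeneracy is a pointwise condition, so we do not need $J'$ to depend continuously on $x$. We conclude that $(D,\Theta_\delta,f^*\cO(d))$ is admissible.

The forms $\Theta_{\delta'}$ with $\delta\leq\delta'\leq1$ are symplectic and cohomologous. By Moser's theorem there is a diffeomorphism $\varphi$, isotopic to the identity, with $\varphi^*\Theta_\delta=\Theta$. Pulling back all the data by $\varphi$ shows that $(D,\Theta,f^*\cO(d))$ is admissible.
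\end{proof}

\section{Proof of Theorem \ref{t:main} and Examples}

For part (3) we use Auroux's theorem that symplectic four-manifolds are branched covers of the plane. We state only the part that we need.

\begin{theorem}\cite[Theorem 1]{Au}\label{t:Auroux}
Let $(D,\sigma)$ be a closed symplectic four-manifold with a compatible almost complex structure $J$, let $A$ be a line bundle with $c_1(A)=[\sigma]$, and let $\epsilon>0$. For all sufficiently large $k$, there are three sections of $A^k$ without common zeros which define a map $f:D\to\CP^2$ with the following property. Near every point, $f$ is a holomorphic map in suitable $C^1$ charts of the source and the target, and the complex structures of these charts are within $\epsilon$ of $J$ and $J_0$ respectively.
\end{theorem}

The negative half of part (1) comes from counting lines.

\begin{lemma}\label{l:GW}
Let $D=\CP^2\subset X$ be a negative divisor as in Theorem \ref{t:main} (1), with $1\leq d\leq3$, and let $\ell\in H_2(X;\Z)$ be the class of a line of $D$. Then $X$ has a nonzero genus zero Gromov--Witten invariant in the class $\ell$.
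\end{lemma}

\begin{proof}
The model form $\Omega_a$ of Section 2 is a K\"ahler form on $\cO(-d)$. So we may choose an $\omega$-compatible $J$ for which a neighborhood of $D$ is biholomorphic to a neighborhood of the zero section of $\cO(-d)$.

Consider a stable genus zero curve in the class $\ell$. A component that is not contained in $D$ meets $D$ non-negatively. Since $\ell\cdot D=-d<0$, some non-constant component lies in $D$. Its area is at least $\omega(\ell)$. So it is a line, covered once, and there is no other non-constant component.

The moduli space is therefore the Grassmannian $G$ of two-dimensional subspaces $S\subset\C^3$. Along a line we have $TX=\cO(2)\oplus\cO(1)\oplus\cO(-d)$. Thus the kernel of the linearized operator consists of the deformations inside $D$, and its cokernel is $H^1(\mathbb P(S),\cO(-d))$. By Serre duality, these cokernels form the bundle
\[
E=\operatorname{Sym}^{d-2}S\otimes\det S
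\]
of rank $d-1$ over $G$, where $E=0$ if $d=1$. In this situation the invariants are computed by integrating against the Euler class of $E$ \cite[Section 7.2]{MS2}.

We insert $3-d$ copies of the class $\PD[D]^2$, which restricts to $d^2$ times the point class of $D$. Each insertion contributes $d^2H$, where $H=c_1(S^*)$. So the invariant is $d^{2(3-d)}\int_G e(E)H^{3-d}$. For $d=1,2,3$ the integral is, respectively,
\[
\int_GH^2=1,\qquad -\int_GH^2=-1,\qquad \int_G\bigl(2H^2+c_2(S)\bigr)=3 . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main} and Theorem \ref{t:filling}]
We first show that the triples in question are admissible. For the plane with $d\geq4$, this is Proposition \ref{p:plane}.

In case (2), three general sections of $A$ have no common zero, because $D$ is a surface. They define a holomorphic map $f:D\to\CP^2$ with $f^*\cO(d)\cong L$. Proposition \ref{p:cover} applies with $J'=J$ and $J''=J_0$.

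In case (3), apply Theorem \ref{t:Auroux} with $\epsilon=\epsilon_4$. Then $f^*\cO(4)\cong A^{4k}$, and the complex structures of the charts provide $J'$ and $J''$ at each point. The operator norm of $J'-J$ does not change when $\sigma$ is rescaled. So Proposition \ref{p:cover} applies to $\Theta=4k\sigma$.

In all these cases, Proposition \ref{p:construction} gives both reversibility and the exact filling. The circle bundle of $\cO(-d)\to\CP^2$ is $S^5/\Z_d$, and its connection form lifts to a multiple of the standard contact form of $S^5$. This proves Theorem \ref{t:filling}.

It remains to treat the plane with $d\leq3$. Gromov--Witten invariants are constant along paths of symplectic forms. By Lemma \ref{l:GW}, any form $\omega'$ joined to $\omega$ by such a path tames an almost complex structure with a stable curve in the class $\ell$. Hence $\omega'(\ell)>0$. A path as in Definition \ref{d:negative} would have $\omega_a(\ell)=0$, so $D$ is not reversible.
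\end{proof}

\begin{proof}[Proof of Corollary \ref{c:Kahler}]
By Moser's theorem, a K\"ahler form on $\CP^2$ is symplectomorphic to a multiple of $\omega_{FS}$. So the plane $D$ is a negative divisor of the type in Theorem \ref{t:main} (1), and the path exists.

Put $Q_s(x,y)=\int_Xx\,y\,[\omega_s]$ for $x,y\in H^2(X;\R)$. Let $K$ be the kernel of the restriction map to $H^2(D;\R)\cong\R$. Then
\[
H^2(X;\R)=\R\cdot\PD[D]\oplus K,
\]
and this decomposition is orthogonal for every $Q_s$. The restriction of $Q_s$ to $K$ does not depend on $s$. It is non-degenerate, because $\omega_0$ is K\"ahler. On the other summand,
\[
Q_s(\PD[D],\PD[D])=-\int_Dc_1(L)\cdot(a-s)c_1(L)=(s-a)\,d^2 .
\]
By Poincar\'e duality, this proves (1).

By the Hodge--Riemann relations, the form $\int_Xx\,y\,\alpha$ of any K\"ahler class $\alpha$ with $\int_X\alpha^3>0$ has $1+2h^{2,0}$ positive eigenvalues, an odd number. For $s>a$, the form $Q_s$ is non-degenerate and has one more positive eigenvalue than $Q_0$, so it has an even number of them. The same holds for all classes near $[\omega_s]$. These classes are symplectic and have positive volume, which proves (2).
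\end{proof}

\begin{example}[a symplectic hyperplane section without the Lefschetz theorem]\label{ex:toric}
Let $Z=\mathbb P(\cO\oplus\cO(d))$ over $\CP^2$, with $d\geq4$. It has disjoint sections $D_-$ and $D_+$ with normal bundles $\cO(-d)$ and $\cO(d)$. Start with any K\"ahler form and reverse $D_-$ away from $D_+$. The class $[\omega_a]$ vanishes on $D_-$, so it is a positive multiple of $\PD[D_+]$. Thus the symplectic class is proportional to the dual of a symplectic plane, although $b_2(Z)=2$. In a projective threefold, an ample divisor isomorphic to $\CP^2$ forces $b_2=1$.
\end{example}

\begin{example}[ample canonical class]
Take $d=4$ in Example \ref{ex:toric}, and let $H$ be the pull-back of the hyperplane class. The classes $H$ and $D_+=D_-+4H$ span the nef cone of $Z$, and $K_Z=H-2D_+$. For $m\geq3$, let $X$ be the double cover of $Z$ branched along a general member of $|2mD_+|$. This member is smooth and disjoint from $D_-$, so $X$ contains two planes with normal bundle $\cO(-4)$. The class $K_X$ is the pull-back of $H+(m-2)D_+$, and is ample. By Corollary \ref{c:Kahler}, the K\"ahler--Einstein form of $X$ can be deformed symplectically to a form without the hard Lefschetz property.
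\end{example}

\begin{example}[resolutions of size zero]
Let $Y$ be a closed symplectic orbifold of dimension six whose singular points are modelled on $\C^3/\Z_d$, with scalar action and $d\geq4$. Remove a small quotient ball around each singular point, and glue in a rescaled copy of the filling in Theorem \ref{t:filling}. The result is a symplectic form on the usual resolution of $Y$. It agrees with the orbifold form outside the balls, and its class is the pull-back of the orbifold class. In particular, no volume is lost. A K\"ahler form on the resolution can never lie in this class, because the class vanishes on the exceptional planes.
\end{example}

\begin{thebibliography}{McD}

\bibitem[Au]{Au} D. Auroux, \emph{Symplectic 4-manifolds as branched coverings of $\CP^2$}, Invent. Math. \textbf{139} (2000), 551--602.

\bibitem[Bo]{Bo} R. Bott, \emph{On a topological obstruction to integrability}, Proc. Sympos. Pure Math. \textbf{16}, Amer. Math. Soc., 1970, 127--131.

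\bibitem[Br]{Br} M. Brunella, \emph{Courbes enti\`eres et feuilletages holomorphes}, Enseign. Math. \textbf{45} (1999), 195--216.

\bibitem[Cho]{Cho} Y. Cho, \emph{Hard Lefschetz property of symplectic structures on compact K\"ahler manifolds}, Trans. Amer. Math. Soc. \textbf{368} (2016), 8223--8248.

\bibitem[Dr]{Dr} T. Dr\u{a}ghici, \emph{The K\"ahler cone versus the symplectic cone}, Bull. Math. Soc. Sci. Math. Roumanie \textbf{42} (1999), 41--49.

\bibitem[EKP]{EKP} Y. Eliashberg, S. S. Kim and L. Polterovich, \emph{Geometry of contact transformations and domains: orderability versus squeezing}, Geom. Topol. \textbf{10} (2006), 1635--1747.

\bibitem[FS]{FS} J. E. Forn{\ae}ss and N. Sibony, \emph{Riemann surface laminations with singularities}, J. Geom. Anal. \textbf{18} (2008), 400--442.

\bibitem[GN]{GN} P. Ghiggini and K. Niederkr\"uger-Eid, \emph{On the symplectic fillings of standard real projective spaces}, J. Fixed Point Theory Appl. \textbf{24} (2022).

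\bibitem[IY]{IY} Yu. Ilyashenko and S. Yakovenko, \emph{Lectures on analytic differential equations}, Grad. Stud. Math. \textbf{86}, Amer. Math. Soc., 2008.

\bibitem[Jo]{Jo} J.-P. Jouanolou, \emph{\'Equations de Pfaff alg\'ebriques}, Lecture Notes in Math. \textbf{708}, Springer, 1979.

\bibitem[LP]{LP} J. Lee and T. H. Parker, \emph{A structure theorem for the Gromov--Witten invariants of K\"ahler surfaces}, J. Differential Geom. \textbf{77} (2007), 483--513.

\bibitem[LU]{LU} T.-J. Li and M. Usher, \emph{Symplectic forms and surfaces of negative square}, J. Symplectic Geom. \textbf{4} (2006), 71--91.

\bibitem[LiP]{LiP} N. Lindsay and D. Panov, \emph{Symplectic and K\"ahler structures on $\CP^1$-bundles over $\CP^2$}, Selecta Math. \textbf{27} (2021).

\bibitem[McD]{McD} D. McDuff, \emph{Symplectic manifolds with contact type boundaries}, Invent. Math. \textbf{103} (1991), 651--671.

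\bibitem[MS1]{MS1} D. McDuff and D. Salamon, \emph{Introduction to symplectic topology}, third edition, Oxford Univ. Press, 2017.

\bibitem[MS2]{MS2} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, second edition, Amer. Math. Soc., 2012.

\bibitem[Sch]{Sch} M. Schlessinger, \emph{Rigidity of quotient singularities}, Invent. Math. \textbf{14} (1971), 17--26.

\bibitem[Siu]{Siu} Y.-T. Siu, \emph{Analyticity of sets associated to Lelong numbers and the extension of closed positive currents}, Invent. Math. \textbf{27} (1974), 53--156.

\bibitem[Su]{Su} D. Sullivan, \emph{Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. \textbf{36} (1976), 225--255.

\bibitem[Yan]{Yan} D. Yan, \emph{Hodge structure on symplectic manifolds}, Adv. Math. \textbf{120} (1996), 143--154.

\bibitem[Zh1]{Zh1} Z. Zhou, \emph{$(\R P^{2n-1},\xi_{\mathrm{std}})$ is not exactly fillable for $n\neq2^k$}, Geom. Topol. \textbf{25} (2021), 3013--3052.

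\bibitem[Zh2]{Zh2} Z. Zhou, \emph{On fillings of contact links of quotient singularities}, J. Topol. \textbf{17} (2024).

\end{thebibliography}
\end{document}
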